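\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbf R}
\newcommand{\p}{\partial}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}
\newcommand{\tg}{\mathbf t}
\newcommand{\Z}{\mathsf z}
\newcommand{\G}{\mathsf g}
\newcommand{\spt}{\operatorname{spt}}

\title{On stray rays and the size of the monopolist's free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The planar monopolist's problem asks for the minimizer of a perturbed Dirichlet energy among nonnegative convex functions on a convex domain $X$. The tame part of its free boundary is known to have dimension one. We determine how large the whole free boundary can be. There are $C^\infty$ domains with positively curved boundary for which it has positive area, and others for which it has any prescribed Hausdorff dimension in $[1,2]$. In all of them the stray rays cover positive area, which disproves a conjecture of McCann, Rankin and Zhang.

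Conversely, for piecewise smooth $\p X$ such behaviour requires contact of infinite order with cubics $x_1x_2^2=c$ at uncountably many points. Thus the whole free boundary has dimension at most one for all polygons, all analytic domains, and an open dense set of smooth domains. The proof includes a conjecture of McCann, O'Brien and Rankin on rays which cross $X$.
\end{abstract}
\maketitle

\section{Introduction}

A seller who knows only the distribution of her buyers' tastes must offer a single menu from which every buyer chooses. Mussa and Rosen \cite{MR} found the best menu for one-dimensional tastes. In the multidimensional model of Rochet and Chon\'e \cite{RC}, with tastes uniformly distributed on a convex set $X\subset\R^2$, the buyers' indirect utility $u$ is the unique solution of
\begin{equation}\label{problem}
\text{minimize}\quad\int_X\Big(\frac12|\nabla u-x|^2+u\Big)\,dx\quad\text{over convex }u\ge0 .
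\end{equation}

The level sets of $\nabla u$ in $\overline X$ are convex and are called \emph{leaves}. The union of the leaves of dimension $2-i$ is denoted $\Omega_i$. Buyers in $\Omega_0$ are excluded, buyers in $\Omega_1$ are bunched, and buyers in $\Omega_2$ receive customized products. The \emph{free boundary} is $X\cap\p\Omega_2$. Since $\Omega_0$ is convex, its interesting part is
\[
\Gamma:=X\cap\p\Omega_1\cap\p\Omega_2 .
\]
A \emph{ray} is a one-dimensional leaf which meets $X$. McCann, Rankin and Zhang \cite{MRZ} showed that each ray has one or two endpoints on $\p X$, which we call its \emph{feet}, and that the normal distortion
\[
\beta:=(\nabla u-x)\cdot\n
\]
is nonnegative on $\p X$, where $\n$ is the outer normal. A ray with a single foot, at which $\p X$ is smooth, is \emph{tame} if $\beta>0$ there and \emph{stray} if $\beta=0$. A ray with two feet is \emph{crossing}.

Near a tame ray $u$ solves a nondegenerate obstacle problem \cite{MRZ}. McCann, O'Brien and Rankin \cite{MOR} deduced that the part $\mathcal T$ of $\Gamma$ on tame rays has Hausdorff dimension at most one. Chen, Figalli and Zhang \cite{CFZ} showed that $\mathcal T$ is locally a $C^1$ curve, in particular for smooth strictly convex $X$. Little was known about the rest of $\Gamma$. It is conjectured in \cite[\S1.2]{MRZ} that stray rays always cover zero area; this is proved there for polygons in the positive quadrant. In \cite[Corollary 1.2]{MOR} the dimension bound is extended to the whole free boundary under two hypotheses. Hypothesis (d) there makes stray rays negligible, and is suggested to hold for potentially all domains. Hypothesis (e), conjectured in general and verified for squares, says that crossing rays meet the free boundary in a set of dimension at most one.

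\subsection{Statement of main results}

Our first result shows that (d), the conjecture of \cite{MRZ}, and the dimension bound itself can all fail.

\begin{theorem}[Wild free boundaries]\label{thm:wild}
There are bounded convex domains $X\subset\R^2$, symmetric in both axes and with $C^\infty$ boundary of positive curvature, of each of the following kinds:
\begin{enumerate}
\item (Positive area) $\Gamma$ has positive Lebesgue measure;
\item (Every dimension) for a given $d\in[1,2]$, $\Gamma$ consists of four Jordan arcs of Hausdorff dimension $d$.
\end{enumerate}
In both cases the stray rays cover a set of positive area. Moreover, the restriction of $u$ solves \eqref{problem} on $X\cap(0,\infty)^2$, so the same phenomena occur in the positive quadrant.
\end{theorem}

For the converse we assume, as in \cite{MOR}, that
\begin{itemize}
\item[(a)] $X\subset\R^2$ is a bounded convex open set;
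\item[(b)] $\p X$ is $C^\infty$ outside a finite set.
\end{itemize}
A \emph{model curve} is a line, or a curve congruent to a branch of $\{x_1x_2^2=c\}$ with $c\ne0$. Let $\Sigma$ be the set of smooth points of $\p X$, not interior to a segment in $\p X$, at which $\p X$ has contact of infinite order with a model curve.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $u$ solve \eqref{problem} on a domain satisfying (a)--(b). Then
\begin{enumerate}
\item (Crossing rays) at most countably many crossing rays meet $X\cap\p\Omega_2$, so hypothesis (e) of \cite{MOR} always holds;
\item (Stray rays) all but countably many stray rays have their foot in $\Sigma$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Polygonal, analytic and generic domains]\label{cor}
Under (a)--(b), if $\Sigma$ is countable then so is the set of stray rays, and $\dim_{\mathcal H}(X\cap\p\Omega_2)\le1$. The set $\Sigma$ is empty for polygons, for domains with real analytic boundary, and for a $C^\infty$-open and dense set of smooth domains with positive boundary curvature.
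\end{corollary}

\begin{proof}
Each nonsmooth point of $\p X$ lies on only one leaf. So the free boundary is covered by $\p\Omega_0$, $\mathcal T$ and countably many rays, and $\dim_{\mathcal H}\mathcal T\le1$ by \cite[Theorem 1.1]{MOR}. An analytic closed curve with $\Sigma\neq\emptyset$ would be contained in a model curve, which is impossible. Finally, along model curves the curvature and its first three arclength derivatives sweep out a two-dimensional semialgebraic subset of $\R^4$. By Thom's transversality theorem, an open dense set of closed curves avoids its closure.
\end{proof}

\begin{remark}[The mechanism]
Parameterize $\Omega_2$ conformally by a half-plane. Let $s(t)$ be the conformal parameter of the tip of the ray with foot $t$. Then $\beta$ is comparable to $ds/dt$, whereas the length of the ray is essentially
\[
\frac1\pi\int\log|s(t)-s(t')|\,dt'.
\]
Letting $ds/dt$ vanish to infinite order on a Cantor set keeps $\beta$, and with it $\p X$, smooth, while the logarithm becomes very irregular. The difficulty is to realize this in an exact solution, since the obstacle cannot be chosen and the only datum is $X$.
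\end{remark}

Conformal maps were used to study planar free boundaries by Lewy and Stampacchia \cite{LS}, and to construct singular ones by Schaeffer \cite{Sch}. The equations along rays come from \cite{MZ,MRZ}. Section \ref{sec:rigid} proves Theorem \ref{thm:rigid}. Sections \ref{sec:local}--\ref{sec:global} are independent of it and prove Theorem \ref{thm:wild}.

\section{The Euler--Lagrange equations along rays}

\subsection{Bunches}

Identify $\R^2$ with $\mathbf C$. Let $\gamma(s)$ traverse an arc of $\p X$ counterclockwise, and put $\e=e^{-i\theta(s)}$ and $\xi=i\e$. A \emph{bunch} is a family of segments $\{\gamma+r\xi\mid0\le r\le R(s)\}$ on which $\nabla u=y(s)$, where $\gamma'\cdot\e$, $\theta'$ and $R$ are positive and
\begin{equation}\label{bunch}
y'=(3\gamma'\cdot\e+2R\theta')\,\e,\qquad \beta|\gamma'|=\tfrac12R^2\theta' .
\end{equation}
In a bunch the area element is $(\gamma'\cdot\e+r\theta')\,dr\,ds$, and
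\begin{equation}\label{hess}
D^2u=\frac{3\gamma'\cdot\e+2R\theta'}{\gamma'\cdot\e+r\theta'}\,\e\otimes\e,\qquad
3-\Delta u=\frac{(3r-2R)\theta'}{\gamma'\cdot\e+r\theta'} .
\end{equation}
The first variation of \eqref{problem} is the measure
\[
\sigma(v):=\int_X[(\nabla u-x)\cdot\nabla v+v]\,dx=\int_X(3-\Delta u)v\,dx+\int_{\p X}\beta v\,d\mathcal H^1 .
\]
The following known facts are used only for Theorem \ref{thm:rigid}.

\begin{proposition}[Structure of solutions \cite{RC,MRZ,CFZ}]\label{known}
Assume (a)--(b).
\begin{enumerate}
\item $u\in C^1(\overline X)\cap C^{1,1}_{\rm loc}(X)$. The lengths of crossing rays are bounded below, and $\nabla u$ is Lipschitz on each component of the complement of their union, with a uniform constant.
\item The zero set of $u$ is a leaf which is not a ray, and it contains $\Omega_0$. The set $X\cap\Omega_2$ is open, and $\Delta u=3$ on it.
\item When $\sigma$ is disintegrated along the leaves in $\{u>0\}$, its conditional measures annihilate affine functions.
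\item Suppose $u,\beta>0$ on a smooth open arc of $\p X$ containing no foot of a crossing ray. Then the leaves through this arc are tame rays forming a bunch, with $y,\theta$ locally Lipschitz.
\end{enumerate}
\end{proposition}

For (1) see \cite[Theorem 1.1, Proposition 2.2, Lemma 2.5]{CFZ}; the interior bound is due to Caffarelli and Lions. Part (2) is \cite[Theorem 1.1]{MRZ}, part (3) is the localization of \cite{RC} as established in \cite{MRZ}, and (4) is in \cite[\S\S5--6]{MRZ}; see also \cite[\S2]{MOR}.

\begin{lemma}[Sufficient condition]\label{suff}
Let $u\in C^{1,1}(\overline X)$ be convex and nonnegative. Suppose that, outside finitely many disjoint bunches, $\Delta u=3\cdot1_{\{u>0\}}$ a.e.\ in $X$ and $\beta=0$ a.e.\ on $\p X$. Then $\sigma(v-u)\ge0$ for all nonnegative convex Lipschitz $v$, and $u$ solves \eqref{problem}.
\end{lemma}

\begin{proof}
The set $\{u=0\}$ contributes $3\int_{\{u=0\}}v$ to $\sigma(v)$. By \eqref{bunch}--\eqref{hess}, a bunch contributes the $d\theta$-integral of
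\[
\int_0^R(3r-2R)v\,dr+\tfrac12R^2v|_{r=0}=\tfrac12\int_0^Rr(R-r)^2v_{rr}\,dr .
\]
Both are nonnegative and vanish for $v=u$. The functional is convex, and Lipschitz competitors are dense.
\end{proof}

\subsection{Complex form of the equations}

If $z$ is conformal and $g$ holomorphic, then
\begin{equation}\label{rep}
\nabla u\circ z=\tfrac32(z+\bar g)
\end{equation}
defines locally a solution of $\Delta u=3$. Its Hessian has eigenvalues $\frac32(1\pm|\omega|)$, where $\omega:=g'/z'$. An arc with $\beta=0$ is an orbit of the field $V:=\nabla u-x$. Since $DV\,\tg=\frac12\tg+\frac32\overline{\omega\tg}$, an orbit with unit tangent $\tg$ has signed curvature $\mathsf k$ given by
\begin{equation}\label{curv}
(V\cdot\tg)\,\mathsf k=-\tfrac32\Im(\omega\tg^2).
\end{equation}
Suppose that, on an interval of the real axis,
\begin{equation}\label{match}
z=\gamma+iRe^{-i\theta},\qquad g'=e^{2i\theta}z'-\tfrac23e^{i\theta}R\theta' .
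\end{equation}
Then $z'\cdot\e=\gamma'\cdot\e+R\theta'$, so $y=\frac32(z+\bar g)$ satisfies the first equation in \eqref{bunch}. If $\gamma'\cdot\e>0$ and $R\theta'\ge0$, then also $|g'|=|e^{i\theta}z'-\frac23R\theta'|\le|z'|$.

\section{Rigidity of stray and crossing rays}\label{sec:rigid}

We discard the finitely many rays with a foot at a nonsmooth point of $\p X$. By continuity of $\nabla u$, leaves through points near a ray $\ell$ lie in a small neighbourhood of $\ell$.

\subsection{Expansion about a ray without distortion}

\begin{lemma}[Laplacian near a ray]\label{lap}
Let $\ell$ be a ray and $x_0\in\ell\cap X$. For a.e.\ $x\in\Omega_1$ near $x_0$, $|\Delta u(x)-3|\le C\beta_x$, where $\beta_x$ is the largest value of $\beta$ at a foot of the ray through $x$.
\end{lemma}

\begin{proof}
Take $\ell$ vertical. The rays in question have length bounded below, are nearly vertical, and are uniformly transversal to $\p X$. Divide them into countably many Borel families, each crossing one horizontal line at a definite distance from the endpoints. Taking this line as $x_2=0$, write the rays as $x_1=\tau+m(\tau)x_2$. Then $m$ is Lipschitz because rays are disjoint, and $y=\nabla u$ is Lipschitz in $\tau$. The Jacobian $J=1+m'x_2\ge0$ is affine on each ray, and $J\Delta u=(1+m^2)y_1'$ is constant there. Arclength at a foot is at most $CJ\,d\tau$.

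By Proposition \ref{known}(3), the mass and first moment of the affine function $3J-J\Delta u$ are balanced by point masses of size at most $C\beta_x\max J$. Hence $|3J-J\Delta u|\le C\beta_x\max J$. For small $\beta_x$ this makes $J$ nearly constant and proves the claim. Otherwise use the interior $C^{1,1}$ bound.
\end{proof}

\begin{lemma}[First order expansion]\label{expand}
Let $\beta=0$ at every foot of a ray $\ell$, and let $p$ be such a foot. If rays $\ell_j\neq\ell$ of length at least $c>0$ have feet $p_j\to p$, then
\[
\theta_j-\theta=o(|p_j-p|),\qquad y_j-y=3\big((p_j-p)\cdot\e\big)\e+o(|p_j-p|).
\]
\end{lemma}

\begin{proof}
Take $p=0$ and $\ell$ along the positive $x_2$-axis, and subtract the tangent plane of $u$ along $\ell$. Write $\ell_j$ as $x_1=w_j(x_2)$ and let $h_j=w_j(c/2)$. Disjointness gives $w_j'=O(h_j)$. Near compact parts of the relative interior of $\ell$ we have $0\le u\le Cx_1^2$, hence $|\p_2u|\le Cx_1^2$ by convexity. Fix $0<a<b<c$. On the trapezoid between $\ell$ and $\ell_j$ with $a<x_2<b$, Lemma \ref{lap} gives $\Delta u=3+o(1)$. The divergence theorem yields
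\[
(b-a)\,y_j\cdot\e=3\int_a^bw_j\,dx_2+o(h_j).
\]
Two intervals with different midpoints give $w_j'=o(h_j)$ and $y_j=3h_j\e+o(h_j)$. Finally $p_j\cdot\e=h_j+o(h_j)$.
\end{proof}

Parameterize $\p X$ by arclength $s$, and describe a ray by its state $(s,y,\theta)$. The lemma says that if a smooth function $\Psi$ vanishes at the states of all the $\ell_j$, then $Z\Psi$ vanishes at the state of $\ell$, where
\[
Z:=\p_s+3(\gamma'\cdot\e)\,\e\cdot\nabla_y .
\]
We apply this to $b(s,y):=(y-\gamma(s))\cdot\n(s)$.

\subsection{Stray rays}

\begin{proof}[Proof of Theorem \ref{thm:rigid}(2)]
Fix $c>0$ and consider the feet of stray rays of length at least $c$. After countably many are discarded, each point of the remaining set $S$ is a limit of points of $S$ from both sides. By induction, $Z^kb=0$ at the corresponding states for every $k$.

Fix $p\in S$, with ray $\ell$. It follows that the normal component of the field $y+3((x-p)\cdot\e)\e-x$ vanishes to infinite order along $\p X$ at $p$. In coordinates centred at its zero, with axes $\e$ and $\xi$, this field is $(2x_1,-x_2)$. Writing $\p X$ as $x_2=\varphi(x_1)$, the function $2x_1\varphi'+\varphi$ is therefore flat at $p$. This means contact of infinite order with a model curve.

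It remains to exclude that $p$ is interior to a segment of $\p X$, say with $\n=-i$. Take $p_1,p_2\in S$ close to $p$ on either side. On a component of $\{\beta>0\}$ in $[p_1,p_2]$, Proposition \ref{known}(4) shows that $\beta'=y'\cdot\n$ has the sign of $\sin\theta$, and that $\theta\in(-\frac\pi2,\frac\pi2)$ increases. This is impossible, as $\beta$ vanishes at both ends of the component. So $\beta=0$ near $p$. By Lemma \ref{lap}, $\Delta u=3$ near the endpoint of $\ell$ in $X$. Then $u$ is analytic there and remains affine along $\ell$ beyond that endpoint, a contradiction.
\end{proof}

\subsection{Crossing rays}

\begin{proof}[Proof of Theorem \ref{thm:rigid}(1)]
Disjoint chords crossing a given segment are linearly ordered, and their endpoints vary monotonically. So in any family of crossing rays, all but countably many members are limits of other members from both sides.

First consider crossing rays with $\beta=0$ at both feet. If there are uncountably many, then $b=Zb=0$ at both feet $p_0,p_1$ of one of them. At $p_0$, with $\gamma'=1$, this says that $y-p_0$ is real and
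\[
3\cos\theta\sin\theta+\mathsf k\,(y-p_0)=0 .
\]
As $\mathsf k\ge0$ and $\cos\theta>0$, we get $(y-p_0)\cdot\xi=(y-p_0)\sin\theta\le0$. Thus $(y-p_0)\cdot(p_1-p_0)\le0$, and likewise $(y-p_1)\cdot(p_0-p_1)\le0$. The sum is $|p_1-p_0|^2\le0$, which is absurd.

Now let $\ell=[p_0,p_1]$ be a limit of crossing rays from both sides, with $\beta(p_0)>0$. Suppose $x_j\in\Omega_2$ converge to $x_0\in\ell\cap X$. The component $G_j\ni x_j$ of the complement of the crossing rays shrinks to $\ell$. It is bounded by two crossing rays, its walls, and by two arcs near $p_0$ and $p_1$. The first arc carries a bunch. Its rays have length bounded below, since $|y'|\ge4\beta/R$, so their directions tend to those of the walls at the ends of the arc. As $\theta'>0$, the walls diverge away from $p_0$. If $\beta(p_1)>0$ they would also diverge away from $p_1$. Hence $\beta(p_1)=0$.

The prolonged rays of the bunch foliate $G_j$. Extend $u$ affinely along them to get $u_1\le u$, and set $v=u-u_1$. Then $v=0$ on the walls, $v(x_j)>0$, and $\sup_{G_j}v\to0$. Where $v>0$ we have $r>R$, so \eqref{hess} and $R\theta'=2\beta/R$ give $3-\Delta u_1\ge c_0>0$, uniformly in $j$. Such points lie in $\Omega_2$ or on rays whose only foot is near $p_1$. By Lemma \ref{lap}, for a fixed small $r_0$ and large $j$,
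\[
\Delta v\ge c_0/2\quad\text{a.e.\ on }\{v>0\}\cap G_j\cap B_{r_0}(x_j).
\]
As in Caffarelli's nondegeneracy lemma \cite{Caf}, the maximum principle for $v-c_0|x-x_j|^2/8$ gives $\sup_{G_j}v\ge c_0r_0^2/8$, a contradiction.
\end{proof}

\section{A bunch with prescribed conformal parameter}\label{sec:local}

In this section space is magnified by $1/\epsilon$ about a boundary point. The domain is then nearly the upper half-plane, and the unmagnified field $V$ is nearly a real constant. We are given
\[
V_*\in\R\setminus\{0\},\qquad\omega_*=|\omega_*|e^{2i\theta_*},\quad0<|\omega_*|<1,\quad|\theta_*|<\tfrac\pi2,\quad V_*\sin2\theta_*<0;
\]
they come from an ellipse in Section \ref{sec:global}. The free datum is a smooth density $\nu\ge0$ supported in $[-\kappa/8,\kappa/8]$, whose size we measure by
\[
[\nu]:=\sup_s\int\log^+\frac1{|s-s'|}\,\nu(s')\,ds'\ \ge\|\nu\|_{L^1}.
\]
Small parameters are chosen in the order
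\begin{equation}\label{order}
\delta,\quad\kappa=\delta^9,\quad\eta,\quad\text{a bound for }[\nu],\quad\alpha,\quad h,\quad\epsilon_1,\quad\epsilon,
\end{equation}
each small in terms of those before it.

\subsection{Boundary values of holomorphic functions}

Write $\|\cdot\|_m$ for the norm of $H^m(\R)$ and $P$ for the projection on negative frequencies. Thus $PF=0$ means that $F$ extends holomorphically to $\Im\zeta>0$, and $v=2\Re Pv$ for real $v$. For real $b$, the function
\[
\mathcal Sb(\zeta):=\frac1\pi\int\frac{b(s')\,ds'}{s'-\zeta}\quad\text{has boundary values}\quad ib(s)-\frac1\pi\int\log|s-s'|\,db(s').
\]
We use the Banach algebras
\[
H^1\ \subset\ \mathcal B:=\{F\in H^{1/2}\mid\hat F\in L^1\}\ \subset\ \mathcal K:=H^{1/2}\cap L^\infty .
\]
Let $A$ be Lipschitz, nowhere zero and constant outside a compact set, with a compactly supported continuous branch of $\arg(A/A(\infty))$. Put $E=A(\infty)\exp\mathcal S\arg(A/A(\infty))$, so that $A/E>0$. For $B\in L^2$, the unique real $\lambda\in L^2$ with $P(A\lambda+B)=0$ is given by
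\begin{equation}\label{RH}
A\lambda+B=E\,\mathcal S\Im(B/E).
\end{equation}

The next estimates are elementary relatives of Calder\'on's commutator theorem \cite{Cal}.

\begin{lemma}[Hankel estimates]\label{hankel}
If $PF=0$ and $m\ge1$, then
\begin{gather*}
\|P(aF)\|_m\le C\|a\|_m\|F\|_1,\qquad\|P(aF)\|_{m-1/2}\le C\|a\|_m\|F\|_0,\\
\|P(aF')\|_{\mathcal B}\le C\|a\|_{3/2}\|F\|_{1/2}.
\end{gather*}
\end{lemma}

\begin{proof}
For $\tau>0$, $\widehat{aF}(-\tau)$ is a multiple of $\int_0^\infty\hat a(-\tau-\tau')\hat F(\tau')\,d\tau'$. Minkowski's inequality and $\|\hat F\|_{L^1}\le C\|F\|_1$ give the first bound. Let $I_0=[0,1)$ and $I_l=[2^{l-1},2^l)$. For $\tau\in I_j$,
\[
|\widehat{aF}(-\tau)|\le C\sum_{l\ge j}\|\hat a\|_{L^2(-I_l)}\|\hat F\|_{L^2(0,2^l)} .
\]
The $l$th term is at most $2^{-lm}a_l\|F\|_0$ with $\|(a_l)\|_{\ell^2}\le C\|a\|_m$, which gives the second bound. With $m=3/2$ and $F'$ in place of $F$, it is at most $2^{-l}a_lb_l$ with $\|(b_l)\|_{\ell^2}\le C\|F\|_{1/2}$. The $\mathcal B$ norm is then at most $C\sum_j\sum_{l\ge j}2^{j-l}a_lb_l\le C\sum_la_lb_l$.
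\end{proof}

Call $F\in L^2(I)$ \emph{holomorphic over} the interval $I$ if it is the distributional boundary value of a holomorphic function of size $O((\Im\zeta)^{-2})$ on the upper half-disc over $I$. For $\varphi\in C_c^\infty(I)$, Stokes' formula with an almost analytic extension of $\varphi$ bounds $P(\varphi F)$ in every $H^j$. The second Hankel estimate now gives the following principle, with bounds:
\begin{itemize}
\item[$(*)$] \emph{If $v=\sum a_jF_j+v_0$ is real, with $a_j\in H^m(I)$, $m\ge1$, $F_j$ holomorphic over $I$ and $v_0\in H^{m-1/2}(I)$, then $v\in H^{m-1/2}_{\rm loc}(I)$.}
\end{itemize}
The sum may be infinite if the products of the norms are summable.

Fix an even $\chi\in C_c^\infty(-1,1)$ which equals $1$ exactly on $[-\frac12,\frac12]$, is nonincreasing on $[0,1]$, and is concave where $\chi\ge\frac12$. Put
\[
\chi_r(s)=\chi(s/r),\qquad\phi_r=1-\chi_{r/2},
\]
so that $\phi_r=1$ on $\spt(1-\chi_r)$. The commutator $[\phi_r,P]$ maps $H^{-1}$ into every $H^j$. Writing $\phi_raw'=a(\phi_rw)'-a\phi_r'w$, we deduce from Lemma \ref{hankel} that, when $Pw=0$,
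\begin{align}
\|P(aw')\|_1&\le C\min\{\|a\|_3\|w\|_0,\ \|a\|_1\|w\|_2\},\label{b1}\\
\|P(aw')\|_{\mathcal B}+\|\phi_\kappa P(aw')\|_1&\le C_\kappa\|a\|_{3/2}(\|w\|_{1/2}+\|\phi_\kappa w\|_1),\label{b2}\\
\|\phi_1P(aw')\|_3&\le C(\|a\|_1+\|\phi_{1/2}a\|_3+\|\phi_1'a\|_4)(\|w\|_0+\|\phi_1w\|_2).\label{b3}
\end{align}

\subsection{A smooth bunch}

We first bring $|\omega|$ up to $1$ on an interval, without much changing its argument. Let $\Theta_0=i-\mathcal S\chi_{14}$. It is real with positive derivative on $(-7,7)$, and on the upper half-plane $0\le\Im\Theta_0\le1$ and $|\Re\Theta_0|\le C\min\{|\zeta|,|\zeta|^{-1}\}$. For a large integer $N$ set
\[
\alpha=\frac{-\log|\omega_*|}{2N},\qquad\Theta(\zeta)=\sum_{j=0}^{N-1}\Theta_0(2^{-j}\zeta),\qquad\Xi=e^{i\theta_*+i\alpha\Theta},\qquad L=14\cdot2^N .
\]
These functions are holomorphic off $[-L,L]$. On the closed upper half-plane,
\begin{equation}\label{Xi}
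|\omega_*|\le|\Xi^2|\le1,\qquad\arg\Xi^2=2\theta_*+O(\alpha),\qquad|\Xi(s)^2|\le e^{-2\alpha}\ \text{ for real }|s|\ge14 .
\end{equation}
For $|\zeta|\ge2L$ we have $\Xi^2=\omega_*+O(\alpha L/|\zeta|)$. As $\alpha\to0$, $\Theta$ converges smoothly on compact intervals to some $\Theta_\infty$ with $\Theta_\infty'>0$ on $(-7,7)$.

Let $\rho^0$ be $\delta$ times a fixed smooth function which is positive on $(-2,2)$ and zero elsewhere. Put $c=e^{-i\theta_*}$.

\begin{lemma}[The limiting smooth bunch]\label{base}
For small $\delta$ there is a real $\vartheta^0$ with $\|\vartheta^0\|_4\le C\delta$ such that, with
\[
R^0=\frac{3\rho^0}{2(\Theta_\infty+\vartheta^0)'},\qquad w^0=\mathcal S(R^0\cos\theta_*),\qquad k^0=2i\vartheta^0(1+\chi_{28}w^{0\prime})-c\rho^0,
\]
we have $Pk^0=0$. These functions are smooth on $(-14,14)$.
\end{lemma}

\begin{proof}
The equation is $\vartheta^0=\Im P(c\rho^0-2i\chi_{28}\vartheta^0w^{0\prime})$. By the first Hankel estimate, its right side contracts a ball of radius $C\delta$ in $H^4$. On $(-14,14)$,
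\[
2i\vartheta^{0\prime}=(k^{0\prime}-2i\vartheta^0w^{0\prime\prime}+c\rho^{0\prime})/(1+w^{0\prime}).
\]
By $(*)$, $\vartheta^0\in H^m_{\rm loc}$ implies $\vartheta^0\in H^{m+1/2}_{\rm loc}$.
\end{proof}

The function $t^0:=s+w^0-icR^0$ is real, and $t^{0\prime}=1+O(\delta)$.

\subsection{Inserting the density}

The rest of the domain will act through data $f=(f_0,f_1,f_2)$, where $f_0\in\mathbf C$, the functions $f_1,f_2$ are holomorphic for $|\zeta|<4L$, and $|f_j|\le\epsilon_1$. These form a convex set $\mathcal E$, compact for locally uniform convergence.

Let $\mathcal Z$ be the set of real triples $(\mu,q,\psi)$ with $\spt q\subset[-\kappa,\kappa]$, $\spt\psi\subset[-6,6]$, $\psi$ absolutely continuous, and
\begin{gather*}
\|\mu\|_{\mathcal B}+\|\phi_1\mu\|_3\le\eta,\qquad\|\phi_\kappa\mu\|_1\le\eta^{2/3},\qquad\|q\|_0\le\delta\eta,\qquad\|q\|_{\mathcal K}\le\eta^{2/3},\\
\|\phi_\kappa\psi\|_1+\|\phi_1\psi\|_2\le\eta^2,\qquad|\psi'|\le\eta^2(1+\nu)\ \text{ on }[-\kappa/2,\kappa/2].
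\end{gather*}
It is convex and weakly compact in $L^2$. Given a point of $\mathcal Z\times\mathcal E$, we define a new triple in four steps. Here $\int q$ denotes the primitive vanishing at $-\infty$.

\emph{Step 1.} Set
\[
\vartheta=\vartheta^0+(1-\chi_1)\mu+\chi_6\textstyle\int q,\qquad\theta=\theta_*+\alpha(\Theta+\vartheta),\qquad\rho=\rho^0+\chi_1\mu .
\]
Let $Q=\frac32\rho/(\Theta'+\vartheta'-q)$ on $[-2,2]$ and $Q=0$ elsewhere.

\emph{Step 2.} Use \eqref{RH}, with $A=1-\chi_\kappa+i\chi_\kappa e^{-i\theta}$, to find the real $\lambda$ for which $Pw=0$, where
\begin{gather*}
t=t^0+\chi_6\textstyle\int\nu+(1-\chi_\kappa)\lambda,\qquad R=Q+\chi_\kappa\lambda,\qquad\gamma=t+i\psi,\\
w=\gamma+iRe^{-i\theta}-s-\chi_{28}f_1 .
\end{gather*}

\emph{Step 3.} Put $a=(e^{2i\alpha\vartheta}-1)/\alpha$, $A_2=2i(1-\chi_1)-c\chi_1$ and
\[
\mathcal G=2i\vartheta-\Xi^{-1}e^{i\alpha\vartheta}\rho+\chi_{28}\big[a(1+w')-2i\vartheta+\alpha^{-1}(e^{2i\alpha\vartheta}f_1'-\Xi^{-2}f_2)\big].
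\]
Find the real $\mu^\sharp$ for which $k:=\mathcal G+A_2(\mu^\sharp-\mu)$ satisfies $Pk=0$.

\emph{Step 4.} Let $q^\sharp=\frac32\rho(R^{-1}-Q^{-1})$ on $[-\kappa,\kappa]$ and zero elsewhere. Let $\psi^\sharp=\chi_6\tilde\psi$, where $V=V_1+iV_2$ and $\tilde\psi$ solve, on $(-7,7)$,
\begin{equation}\label{ode}
\begin{aligned}
V'&=\epsilon\,[\,3(\gamma'\cdot\e+\alpha\rho)\e-\gamma'\,],&V(-3)&=V_*+f_0,\\
V_1\tilde\psi'&=V_2t'+\tfrac34\epsilon\alpha R\rho,&\tilde\psi(-3)&=h .
\end{aligned}
\end{equation}

\begin{proposition}[Invariance]\label{inv}
With the choices \eqref{order}, the map $\Phi(\mu,q,\psi;f)=(\mu^\sharp,q^\sharp,\psi^\sharp)$ is continuous from $\mathcal Z\times\mathcal E$ to $\mathcal Z$. The functions $w,R,\rho$ are bounded in $\mathcal K$ uniformly in $\nu$, and $R,\rho$ are comparable to $\delta$ on $[-1,1]$.
\end{proposition}

\begin{proof}
Write $\dot\vartheta=\vartheta-\vartheta^0$ and $\dot w=w-w^0$. Constants $C$ are independent of \eqref{order}, and $C_\kappa$ depends on $\delta$ only. Terms which become small with the parameters chosen after $\eta$ are taken to be at most $\eta^3$. Since $\dot\vartheta$ is locally constant on $\kappa<|s|<\frac12$,
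\[
\|\dot\vartheta\|_1+\|\phi_{1/2}\dot\vartheta\|_3+\|\phi_1'\dot\vartheta\|_4\le C\eta,\qquad\|\dot\vartheta\|_{3/2}\le C\eta^{2/3}.
\]

In Step 2 we have $\dot w=A\lambda+B$, where
\[
B=\chi_6\textstyle\int\nu+i\psi-\chi_{28}f_1+i(Qe^{-i\theta}-cR^0).
\]
Thus $\|B\|_{L^2\cap L^4}+\|\phi_1B\|_2\le C\eta$ and $\|\phi_\kappa B\|_1\le C_\kappa\eta^{2/3}$. The function $A$ is bounded away from zero, and $\arg A$ is supported in $[-\kappa,\kappa]$ with Lipschitz constant $C/\kappa$. So $|E^{\pm1}|\le C$, the derivatives of $E$ are bounded for $|s|\ge\frac18$, and $\|E^{\pm1}-1\|_1\le C_\kappa$. By \eqref{RH} and the $L^p$ boundedness of $\mathcal S$,
\begin{equation}\label{west}
\|\dot w\|_0+\|\phi_1\dot w\|_2+\|\lambda\|_{L^4}\le C\eta,\qquad\|\phi_\kappa\dot w\|_1+\|\phi_\kappa\lambda\|_1\le C_\kappa\eta^{2/3}.
\end{equation}
Next, $\Im(B/E)$ is the sum of a function with $\mathcal B$ norm at most $C_\kappa\eta$ and of $b=\chi_6\int j\nu$, for some function $j$ with $|j|\le C$. The logarithmic formula for $\mathcal S$ gives $\|\mathcal Sb\|_{L^\infty}\le C[\nu]$, and the square of the $\dot H^{1/2}$ seminorm of $b$ is at most $C\|b'\|_{L^1}\|\mathcal Sb\|_{L^\infty}$. Hence
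\[
\|\dot w\|_{\mathcal K}+\|\lambda\|_{\mathcal K}\le C_\kappa\eta .
\]
In particular $\rho,Q,R$ are comparable to $\delta$ on $[-1,1]$. Since $q^\sharp=-\frac32\rho\chi_\kappa\lambda/(QR)$,
\[
\|q^\sharp\|_0\le C\delta^{-1}\kappa^{1/4}\eta\le\delta\eta,\qquad\|q^\sharp\|_{\mathcal K}\le C_\kappa\eta\le\eta^{2/3}.
\]

Step 3 reads $P(A_2\mu^\sharp+P\mathcal N)=0$, where
\[
\mathcal N:=\mathcal G-k^0-A_2\mu=2i\chi_6\textstyle\int q+2i\chi_{28}(\dot\vartheta w^{0\prime}+\vartheta^0\dot w'+\dot\vartheta\dot w')+\mathcal N_1 .
\]
The remainder $\mathcal N_1$ collects the terms containing $f$, $a-2i\vartheta$ or $\Xi^{-1}e^{i\alpha\vartheta}-c$. By \eqref{b2}--\eqref{b3}, its projection is $O(\alpha+\epsilon_1/\alpha)$ in the three norms used for $\mu$. Apply \eqref{b1} and \eqref{b3} to the two terms linear in $(\dot\vartheta,\dot w)$, each of which carries a factor $\delta$. Apply \eqref{b2} and \eqref{b3} to the quadratic term. As $A_2$ is a fixed smooth function, \eqref{RH} gives
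\[
\|\mu^\sharp\|_{\mathcal B}+\|\phi_1\mu^\sharp\|_3\le C\delta\eta+C_\kappa\eta^{4/3}\le\eta,\qquad\|\phi_\kappa\mu^\sharp\|_1\le C_\kappa\eta\le\eta^{2/3}.
\]

In Step 4, $t'=t^{0\prime}+\nu$ on $[-\kappa/2,\kappa/2]$, and \eqref{west} controls $t$ elsewhere. So $\|\gamma'\|_{L^1(-7,7)}\le C$ and $|V-V_*|\le\epsilon_1+C\epsilon$. By \eqref{ode}, $\psi^\sharp$ obeys the bounds required of $\psi$, with $C_\kappa(h+\epsilon_1+\epsilon)$ in place of $\eta^2$.

Finally, weakly convergent sequences in $\mathcal Z$ converge in $L^p_{\rm loc}$ for $p<\infty$, and $\vartheta,E,V$ then converge locally uniformly. Writing $aw'=(aw)'-a'w$, each step passes to the limit in distributions.
\end{proof}

At a fixed point of $\Phi(\cdot;f)$, define holomorphic functions
\begin{equation}\label{zg}
z=\zeta+w+f_1,\qquad g'=\Xi^2(1+w'+\alpha k)+f_2 .
\end{equation}
The equation $q^\sharp=q$ says that $\Theta'+\vartheta'=\frac32\rho/R$ on $(-2,2)$. Thus, on $[-14,14]$,
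\begin{equation}\label{system}
z=\gamma+iRe^{-i\theta},\qquad g'=e^{2i\theta}z'-\alpha e^{i\theta}\rho,\qquad\alpha\rho=\tfrac23R\theta' .
\end{equation}
This is \eqref{match} on $[-7,7]$, where $\theta$ is real. Also $R>0$ exactly on $(-2,2)$. On $[-3,3]$, \eqref{ode} is the magnified form of \eqref{bunch}.

\subsection{Regularity of fixed points}

\begin{lemma}[Estimates independent of the density]\label{reg}
At a fixed point, $z,g',\gamma,\theta,R,\rho,V$ are smooth on $(-7,7)$. The following bounds are independent of $\nu$ and of the parameters after $\kappa$ in \eqref{order}.
\begin{enumerate}
\item All their derivatives are bounded on compact subsets of $\kappa/5\le|s|<7$.
\item Let $|s_0|\le\kappa/3$ and $\ell\le\kappa/20$. If $\ell^j|t^{(j)}|\le M_j$ on $[s_0-\ell,s_0+\ell]$ for all $j\geq1$, then $\ell^j(|R^{(j)}|+|\rho^{(j)}|)(s_0)$ is bounded in terms of $j$ and the sequence $(M_i)$.
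\item For any interval $I$ with $\spt\nu\subset I\subset[-\kappa/8,\kappa/8]$, and $|s|\le2$,
\[
R(s)=\frac1\pi\int_I\log|s-s'|\,(\gamma'\cdot\e)(s')\,ds'+\mathcal R(s),
\]
where $|\mathcal R(s_1)-\mathcal R(s_2)|\le C(|t(s_1)-t(s_2)|+|s_1-s_2|^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
All Sobolev spaces here are local. By \eqref{system}, the function
\begin{equation}\label{K}
K:=az'-\Xi^{-1}e^{i\alpha\vartheta}\rho=k+\alpha^{-1}(\Xi^{-2}f_2-f_1')
\end{equation}
extends holomorphically. By \eqref{ode}, $\psi$ and $V$ belong to $H^m$, $m\ge1$, wherever $t,R,\rho,\theta$ do.

\emph{The region $\frac13<|s|<7$.} Here $\mu\in H^3$ and $z',K\in H^1$. Suppose $\mu\in H^m$. Differentiating \eqref{K} gives
\[
\big(b_0+b_1(z'-1)\big)\mu'=K'-az''+b_2+b_3z',
\]
with $b_j\in H^m$, $b_0=A_2+O(\alpha)$ and $|b_1|\le2$. On small half-discs $|z'-1|\le C\delta$, so we may divide and expand in powers of $z'-1$. The $H^m$ norm of $(b_1/b_0)^j$ is at most a polynomial in $j$ times $\sup|b_1/b_0|^j$. So $(*)$ applies and gives $\mu\in H^{m+1/2}$. Hence $\theta,\rho,R$ are smooth. Then $z'=(1+i\chi_6V_2/V_1)t'$ up to a term as regular as $t$, and $(*)$ makes $t$ smooth, half a derivative at a time.

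\emph{The region $|s|<\frac12$.} Suppose $\lambda,\rho\in H^m$ on a subinterval, with $m\ge1$. Then $t,R,z\in H^m$, and $\vartheta\in H^{m+1}$ by \eqref{system}. Solving \eqref{K} for $\rho$ and using $(*)$ gives $\rho,Q\in H^{m+1/2}$. Differentiating the first equation of \eqref{system} gives
\[
z'=\big[(1-\chi_\kappa)(1+iV_2/V_1)+i\chi_\kappa e^{-i\theta}\big]\lambda'\quad\text{modulo }H^{m-1/2}.
\]
The bracket is in $H^m$ and bounded away from zero, so $\lambda\in H^{m+1/2}$ by $(*)$.

For $|s|>\kappa/4$ this induction starts from \eqref{west} and the definition of $\mathcal Z$. For $|s|<\kappa/2$, $\gamma$ is Lipschitz and $\vartheta\in H^{3/2}$. Applying $(*)$ to $iR=e^{i\theta}z-e^{i\theta}\gamma$ gives $R,z\in H^1$, and applying it to \eqref{K} gives $\rho\in H^1$. This proves smoothness and (1).

\emph{Proof of (2).} The primitive of $K_0:=K-a(s_0)z'$ vanishing at $s_0$ is $O(|\zeta-s_0|)$ on the boundary of the unit half-disc. On the diameter this follows from \eqref{K} by integrating by parts, since $a$ is Lipschitz and $z,\rho$ are bounded. On the semicircle $K_0$ is bounded. By the maximum principle the bound holds inside.

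Now use the variable $\hat\zeta=(\zeta-s_0)/\ell$. Cauchy's estimate gives $|K_0|\le C/\Im\hat\zeta$ for $|\hat\zeta|<1$. Equation \eqref{K} keeps its form, with $K_0$ and $(a-a(s_0))/\ell$ in place of $K$ and $a$. The supremum norm and $\dot H^{1/2}$ seminorm are scale invariant, so $(a-a(s_0))/\ell$ and $\theta$ are bounded in $H^{3/2}(-1,1)$. The argument for $|s|<\kappa/2$ therefore applies with constants independent of $\ell$.

\emph{Proof of (3).} Let $\varphi=\chi_{\kappa/2}$. By Lemma \ref{hankel}, the projection $P$ of
\[
\varphi e^{i\theta}z=\varphi\,\gamma\cdot\e+i\varphi(\gamma\cdot\xi+R)
\]
is bounded in $H^1$. So, up to a function bounded in $H^1\subset C^{1/2}$, the imaginary part is $\frac1\pi\int\log|s-s'|\,d(\varphi\,\gamma\cdot\e)(s')$. The density $(\varphi\,\gamma\cdot\e)'-1_I\gamma'\cdot\e$ is bounded, and $|\gamma'|\le Ct'$ on $\spt\varphi$. This proves (3) for $|s|\le\kappa/4$, and (1) covers the remaining $s$.
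\end{proof}

Interpolating between \eqref{west} and Lemma \ref{reg}(1), we may decrease $\eta$ so that fixed points satisfy
\begin{equation}\label{nondeg}
|z'-1|\le C\delta\ \text{ for }\kappa/3\le|s|\le3L,\qquad t'\ge\tfrac12,\ \ \gamma'\cdot\e>0,\ \ \theta'>0\ \text{ on }[-3,3].
\end{equation}

\section{Densities concentrating on a Cantor set}

\subsection{The logarithmic potential}

Start from $[0,1]$ as generation $0$. Intervals of generation $k$ have length $2^{-k-1}(1+2^{-k})$. Each contains two children, placed so as to leave three gaps of length $4^{-k-1}/3$. The resulting Cantor set $\mathcal C$ has measure $\frac12$.

For $I$ of generation $k$, let $I^+$ be its open $4^{-k}/9$-neighbourhood. Choose $\varphi_I\in C_c^\infty(I^+)$ with $1_I\le\varphi_I\le1$ and $|\varphi_I^{(j)}|\le C_j4^{kj}$. Given numbers $r_I\ge0$ with
\[
r(t):=\sum_{I\ni t}r_I\le1\quad\text{on }\mathcal C,
\]
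put
\[
h_I=k+r_I/|I|,\qquad W=\sum_Ih_I\varphi_I,\qquad F'=e^{-W}.
\]
Define $W_n,F_n$ in the same way, using generations $k\le n$ only. Suppose $t$ lies in some $I^+$ of generation $k$ but in none of generation $k+1$. Then
\begin{equation}\label{W}
W(t)\ge k(k-1)/2,\qquad|W^{(j)}|\le C_j8^{kj}\ \text{ within distance }c8^{-k}\text{ of }t\quad(j\ge1).
\end{equation}
The same holds for $W_n$, if only generations up to $n$ are counted. Let $J=[-1,2]$.

\begin{lemma}[Prescribing the potential]\label{pot}
We have $\sup_t\int_J\log^+(1/|F(t)-F(t')|)\,dt'\le C$. For Lipschitz $A$, let
\[
U(t)=\int_J\log|F(t)-F(t')|\,A(t')\,dt'.
\]
Then $U+Ar$ oscillates by at most $Ck2^{-k}$ on $\mathcal C\cap I$, for each $I$ of generation $k\ge1$. If the series for $r$ converges uniformly, then $U$ is continuous.
\end{lemma}

\begin{proof}
Let $t\ne t'$ lie in $J$, and let $k$ be the last generation in which they share an $I^+$, with $k=-1$ if there is none. Then $[t,t']$ contains a point outside every $I^+$ of generation $k+1$. Apply \eqref{W} there, and note that $8^{-k}\ge c|t-t'|^3$. This gives the second inequality in
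\begin{equation}\label{log}
\sum_{I\ni t,t'}h_I-\log3\ \le\ \log\frac1{|F(t)-F(t')|}\ \le\ \sum_{I^+\ni t,t'}h_I+3\log\frac C{|t-t'|};
\end{equation}
the first is immediate. Since $h_I|I^+|\le C(k2^{-k}+r_I)$, the first claim follows. If the series for $r$ converges uniformly, \eqref{log} makes the integrands uniformly integrable, and so $U$ is continuous.

For $t\in\mathcal C$ let $I_j\ni t$ have generation $j$, and let $S_j=h_{I_0}+\dots+h_{I_j}$. Write
\[
\log|F(t)-F(t')|=-\sum_{I\ni t,t'}h_I+E(t,t').
\]
By \eqref{log} and $h_{I_j}|I_j^+\setminus I_j|\le C2^{-j}$, we have $\int_{I_{k-4}}|E(t,t')|\,dt'\le Ck2^{-k}$ for $k\ge4$. If $t'\notin I_{k-4}$, then $[t,t']$ contains an end gap of $I_{k-4}$, so $|F(t)-F(t')|\ge c4^{-k}e^{-S_{k-4}}$. Meanwhile $F$ oscillates on $I_k$ by at most $e^{-S_k}\le Ce^{-4k-S_{k-4}}$. For such $t'$, $E(\cdot,t')$ thus oscillates by at most $C2^{-k}$ on $\mathcal C\cap I_k$. Finally, with $A_j$ the mean of $A$ on $I_j$,
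\[
\sum_jh_{I_j}\int_{I_j}A-A(t)r(t)=\sum_jj|I_j|A_j+\sum_jr_{I_j}(A_j-A(t)).
\]
Splitting the sums at $j=k$ bounds their oscillation on $\mathcal C\cap I_k$ by $Ck2^{-k}$.
\end{proof}

\subsection{Smoothness of the fixed boundary}

Transplant $\mathcal C,J,r,W,W_n$ by the map $t\mapsto t^0(0)+\varsigma t$, keeping their names. Normalize the primitives $F,F_n$ of $e^{-W},e^{-W_n}$ to equal $t$ to the left of $J$. Define $\nu_n$ by
\[
t^0+\textstyle\int\nu_n=F_n^{-1}\circ t^0 .
\]
Then $\nu_n\ge0$ is smooth and supported in $|s|\le C\varsigma$. As $W_n\le W$, Lemma \ref{pot} gives $[\nu_n]\le C\varsigma\log(1/\varsigma)$. Fix $\varsigma$ so small that Section \ref{sec:local} applies to every $\nu_n$. The remaining parameters are chosen after $\varsigma$, independently of $n$.

\begin{lemma}[Uniform smoothness and convexity]\label{smooth}
At fixed points with $\nu=\nu_n$, regard $\psi,\theta,V$ on $-3\le s\le3$ as functions of $t$. They are bounded in every $C^j$ uniformly in $n$, and $\psi_{tt}\ge c\epsilon$ with $c>0$ independent of $n$.
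\end{lemma}

\begin{proof}
For $|s|\le\kappa/2$ we have $s_t=e^{-W_n}/t^{0\prime}$. At a point of generation $k$ as in \eqref{W}, Lemma \ref{reg}(2) applies with $\ell=c8^{-k}s_t$, and on that interval $s_t$ varies by a bounded factor. The chain rule gives
\[
|\p_t^jR|+|\p_t^j\rho|\le C_j8^{kj},\qquad|\p_t^js_t|\le C_j8^{kj}e^{-k(k-1)/2}.
\]
Outside all the $I^+$, use $k=0$ or Lemma \ref{reg}(1). Hence $s_t\rho/R$, $s_t\rho$ and $s_t\rho R$ are bounded in every $C^j$, uniformly in $n$ and $\alpha$. By \eqref{ode} and \eqref{system},
\[
\theta_t=\frac{3\alpha s_t\rho}{2R},\qquad V_t=\epsilon[3(\gamma_t\cdot\e+\alpha s_t\rho)\e-\gamma_t],\qquad\psi_t=\frac{V_2+\frac34\epsilon\alpha s_t\rho R}{V_1}.
\]
These give the $C^j$ bounds, and $\psi_{tt}/\epsilon=-3\sin(2\theta_*)/(2V_*)+O(\alpha+\epsilon_1)>0$.
\end{proof}

\section{Closing up the domain}\label{sec:global}

\subsection{A nearly circular ellipse}

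Let $\Z(\tau)$ be holomorphic on a neighbourhood of $|\tau|=1$ invariant under $\tau\mapsto1/\bar\tau$, and put
\begin{equation}\label{refl}
\G(\tau)=-\overline{\Z(1/\bar\tau)} .
\end{equation}
With $(\Z,\G)$ in \eqref{rep}, $\nabla u$ vanishes on the image of the unit circle, which will be $\p\Omega_0$. Moreover $V=\frac12\Z(\tau)-\frac32\Z(1/\bar\tau)$. The choice $\Z=\tau$ has $\omega=\tau^{-2}$ and $V=0$ on $|\tau|=\sqrt3$; it is the solution for a disc. Let $e_b(x)=(1-b)x_1^2+(1+b)x_2^2-3$.

\begin{lemma}[Background solutions]\label{ellipse}
For small $b>0$, any integer $M\ge1$, and then small $p_1$, there are $\varrho$ near $\sqrt3$ and a holomorphic $\Z_{p_1}$ near the identity on $\frac13\le|\tau|\le3$ such that
\[
e_b=0,\qquad V\cdot\nabla e_b=p_1(x_1x_2)^{2M}\qquad\text{on }\Z_{p_1}(\{|\tau|=\varrho\}).
\]
They depend analytically on $p_1$, and $\Z_{p_1}$ commutes with reflection in both axes. For $p_1=0$, $V$ vanishes on the ellipse only at its vertices. Two are saddles, with the ellipse as stable curve, and two are repelling nodes. We can choose $b$ so that the ratio $\Lambda_0$ of normal to tangential eigenvalue at the nodes exceeds $1$ and is not an integer.
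\end{lemma}

\begin{proof}
Seek $\Z=A(\tau/\varrho)+B(1/(\varrho\tau))$, where $A,B$ are odd real power series with norm $\sum|c_j|2^{j}$. On $\tau=\varrho e^{i\phi}$, the two equations define an analytic map of $(A,B,\varrho)$ into pairs of series $\sum c_j\cos j\phi$, $j$ even, with the same norm. Linearize at the disc and write the variation of $\Z$ as $\tau H(\tau)$. The linearized equations prescribe the harmonic function $\Re H+\dot\varrho\log|\tau|/(\varrho\log\varrho)$ on the two circles $|\tau|=\varrho^{\pm1}$. This problem is uniformly invertible mode by mode, so the implicit function theorem applies.

The derivative in $b$ has $H=H_+\tau^2+H_-\tau^{-2}\ne0$ and $e^{-i\phi}\dot V=\frac4{\sqrt3}(H_+e^{2i\phi}-H_-e^{-2i\phi})$. Its real part vanishes, so $H_+=H_-\neq0$. The tangential component of $V$ is therefore $cb\sin2\phi+O(b^2)$ in $C^1$, with $c\ne0$, and it vanishes on the axes by symmetry. Since $DV$ is symmetric with trace $1$, the description of the zeros follows. Finally $\Lambda_0$ is continuous in $b$ and tends to infinity as $b\to0$.
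\end{proof}

Fix such a $b$, and $M$ with $2M>\Lambda_0$. Any symmetric analytic field close to $V$ has a zero on the axis near each vertex. Through it passes a unique analytic invariant curve transversal to the axis. This curve is symmetric and depends analytically on the field. These facts are the stable manifold theorem at the saddles and Poincar\'e's linearization theorem at the nonresonant nodes \cite{IY}. Let $C^\pm$ be the continuations of the two such curves into the first quadrant. For $p_1=0$ both are the ellipse.

For $p=(p_1,p_2)$ let $\tau_p=(\varrho+p_2)e^{i\pi/4}$, and let $x_*=\Z_0(\tau_0)$. Fix a short transversal to the ellipse on each side of $x_*$. Let $m^\pm(p)$ be the signed distance, along the transversal on the side of $C^\pm$, from $C^\pm$ to the orbit through $\Z_{p_1}(\tau_p)$.

\begin{lemma}[Transversality]\label{trans}
The map $m=(m^+,m^-)$ is a local diffeomorphism at $p=0$, and $m(0)=0$.
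\end{lemma}

\begin{proof}
Use $e_b$ and the polar angle $\phi$ as coordinates. The first variation $n(\phi)$ of an invariant curve in the direction $\dot p$ solves
\[
v\,n'=\Lambda n+\dot p_1(x_1x_2)^{2M},
\]
where $v$ is the angular velocity along the ellipse and $\Lambda$ is analytic. If $Dm(0)\dot p=0$, the variations of $C^+$, $C^-$ and the orbit coincide. They then give one solution $n$, analytic on $[0,\pi/2]$. At the node it vanishes to order $2M$, because $\Lambda_0$ is not an integer. A positive solution $n_0$ of the homogeneous equation vanishes to order $\Lambda_0$ at the node and blows up at the saddle. So $n/n_0\to0$ at both ends, while $(n/n_0)'=\dot p_1(x_1x_2)^{2M}/(vn_0)$ has one sign. Hence $\dot p_1=0$ and $n=0$, and then $\dot p_2=0$.
\end{proof}

\subsection{Gluing}

Let $\tg=ic_*\tau_0\Z_0'(\tau_0)$, with $c_*>0$, be the unit tangent at $x_*$. In Section \ref{sec:local} take $V_*=V(x_*)\cdot\tg$ and $\omega_*=\tg^2\omega(x_*)$. The sign condition there follows from \eqref{curv}.

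\begin{proposition}[Approximating solutions]\label{glue}
For small $\epsilon$ and every $n$ there is a symmetric convex domain $X_n$ whose solution $u_n$ satisfies the hypotheses of Lemma \ref{suff}. It has one bunch in each quadrant, similar to that of a fixed point with $\nu=\nu_n$. The curves $\p X_n$ are bounded in every $C^j$ and have curvature bounded below by a positive constant, uniformly in $n$.
\end{proposition}

\begin{proof}
\emph{The holomorphic functions.} Restrict to $|p|\le p_0$, where $p_0$ is chosen after $\epsilon_1$ and before $\epsilon$. Define $\zeta(\tau)$ by $\tau=\tau_p(1+ic_*\epsilon\zeta)$. Let $D$ be the annulus $1<|\tau|<2$ with the wedge
\[
\{\Im\zeta\le\min(0,\,2L-|\Re\zeta|)\}
\]
and its three mirror images removed.

Take any point of $\mathcal Z\times\mathcal E$. For $|s|>28$, $w$ is real and $k$ is imaginary. So both extend by reflection to $\mathbf C\setminus[-28,28]$ and are $O(1/|\zeta|)$. Outside the wedge, define $G$ by
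\[
G'=\Xi^2(1+w'+\alpha k)-\omega_*,\qquad G(i)=0;
\]
it grows logarithmically. With $S$ running over the four symmetries generated by the axes, set
\[
\Z(\tau)=\Z_{p_1}(\tau)+\sum_SS\,Y(S\tau),\qquad Y(\tau)=\epsilon\tg\Big[w(\zeta(\tau))-\overline{G(\zeta(1/\bar\tau))}\Big],
\]
and define $\G$ by \eqref{refl}. Define $f^\sharp$ and a point $x_0$ by
\begin{gather*}
\Z=x_0+\epsilon\tg(\zeta+w+f_1^\sharp),\quad f_1^\sharp(0)=0,\qquad d\G/d\zeta=\epsilon\bar\tg(G'+\omega_*+f_2^\sharp),\\
\tfrac12\Z+\tfrac32\bar\G=\tg(V_*+f_0^\sharp)\quad\text{at }\zeta=-3 .
\end{gather*}
Apart from $\epsilon\tg w$ and $\epsilon\bar\tg G$, the terms added to the background are holomorphic on a fixed disc about $\tau_0$ and of size $O(\epsilon\log(1/\epsilon))$ there. Thus $f^\sharp\in\mathcal E$ for small $p_0$ and $\epsilon$. It depends continuously on $(\mu,q,\psi,f,p)$.

Let $\mathcal F$ be the compact set on which $(\mu^\sharp,q^\sharp,\psi^\sharp,f^\sharp)=(\mu,q,\psi,f)$. On $\mathcal F$, the pair $(\Z,\G)$ is locally the rescaling of \eqref{zg}. By \eqref{system}, the solution $V$ of \eqref{ode} is then the rotation by $\bar\tg$ of the true value of $y-x$ at the foot $x=x_0+\epsilon\tg\gamma$.

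\emph{Univalence and convexity on $\mathcal F$.} Away from $|s|\le\kappa$ and its mirror images, $\Z|_{\p D}$ is $C^1$-close to the identity, by \eqref{nondeg}. The arc $z([-3,3])$ meets each of the disjoint half-lines $\{\gamma+r\xi\mid r\ge0\}$ once, and $|z-s|\le C\delta$ on it. So $\Z$ maps $\p D$ injectively onto two nested Jordan curves, preserving orientation. By the argument principle it is univalent on $D$.

Next, $|\omega|=1$ on $|\tau|=1$. We have $|\omega|\le1$ for $|s|\le2$ by \eqref{match}, and $|\omega|=|\Xi^2|\le1$ for $2\le|s|\le14$ by \eqref{system}. For $14\le|s|\le2L$, \eqref{Xi} and \eqref{zg} give
\[
|\omega|\le e^{-2\alpha}(1+C\alpha\delta)+C\epsilon_1<1 .
\]
On the rest of $\p D$, $\omega$ is close to $\tau^{-2}$ with $|\tau|>\frac32$. Hence $|\omega|<1$ in $D$.

\emph{Continuing the fixed boundary.} For $2\le|s|\le3$ we have $R=0$, and $\gamma$ is an orbit of $V$. We claim that its continuation stays in $\Z(\overline D)$. By symmetry of the argument, consider $s\ge3$. There $\tilde\psi=h+O(\epsilon_1)$ and $V_2/V_1=O(\epsilon_1)$. As long as $\chi_6\ge\frac12$, concavity gives $1-\chi_6\le3|\chi_6'|$, so
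\[
\psi'-(V_2/V_1)t'=\chi_6'\tilde\psi-(1-\chi_6)(V_2/V_1)t'\le0 .
\]
By comparison, the orbit stays on or above $z(\R)$. From there until $\Re\zeta=3L$, it has height $h+O(L\epsilon_1)$, while the boundary has height at most $h/2+O(\epsilon_1)$. After that its small slope keeps it away from the wedge. This proves the claim.

As $\epsilon\to0$, $V$ converges to the background field uniformly, and smoothly away from the wedges. So the signed distances from $C^\pm$ to this orbit equal $m(p)+\mathrm{err}$, where err is continuous on $\mathcal F$ and tends to zero uniformly. Extend err by Tietze's theorem, with the same bound. Schauder's theorem gives a fixed point of
\[
(\mu,q,\psi,f,p)\longmapsto\big(\mu^\sharp,q^\sharp,\psi^\sharp,f^\sharp,m^{-1}(-\mathrm{err})\big).
\]
At this point the two continuations of $\gamma$ are $C^+$ and $C^-$. Together with their mirror images they form a smooth closed curve $\p X_n$, which is $C^1$-close to the ellipse.

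\emph{Curvature.} Lemma \ref{smooth} covers $\gamma([-3,3])$. On the rest of the curve within distance $r_0$ of $x_*$, \eqref{zg} gives
\[
\tg^2\omega=\Xi^2+O(\alpha+\epsilon_1+r_0),\qquad V=V_*\tg+O(\epsilon_1+r_0).
\]
For a fixed small $r_0$, \eqref{curv} and \eqref{Xi} bound the curvature below by a positive constant. Elsewhere in the quadrant the curve converges smoothly to the ellipse as $p_0,\epsilon\to0$. For fixed $\epsilon$, the $C^j$ bounds follow from Lemmas \ref{smooth} and \ref{reg}(1), and from Cauchy's estimates where the orbit has left $\Z(\p D)$.

\emph{The solution.} Define a vector field on $X_n$ as $0$ inside $\Z(\{|\tau|=1\})$, by \eqref{rep} on $\Z(D)\cap X_n$, and as the constant $y(s)$ along each segment of the four bunches. These sets fill $X_n$. The field is continuous, and its derivative is bounded, symmetric and nonnegative, by $|\omega|<1$ and \eqref{hess}. So it is the gradient of a convex $u_n$ which vanishes on an open set and is therefore nonnegative. The bunches satisfy \eqref{bunch}, and $\beta=0$ on the rest of $\p X_n$.
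\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
Along a subsequence, $\p X_n$ converges smoothly to a curve $\p X$ of positive curvature. The Hessians of $u_n$ are uniformly bounded, so $u_n\to u$ in $C^1$. The inequality of Lemma \ref{suff} passes to the limit, and $u$ solves \eqref{problem} on $X$. The same argument applies on $X\cap(0,\infty)^2$, since $\beta=0$ on the axes by symmetry.

Use $t$ as the parameter. By Lemma \ref{smooth}, $\gamma_n,\theta_n,y_n$ converge smoothly, and $(t,r')\mapsto\gamma+r'\xi$ is a smooth chart in the limit. Since $t^0(s)=F_n(t)$, Lemma \ref{reg}(3) gives, near $J$,
\[
R_n(t)=\int_J\log|F_n(t)-F_n(t')|\,A_n(t')\,dt'+\mathcal R_n(t).
\]
Here $A_n=\frac1\pi\p_t\gamma_n\cdot\e_n$ converges smoothly to some $A>0$. The $\mathcal R_n$ converge uniformly, along a subsequence, to a function $\mathcal R$ which oscillates by at most $C2^{-k}$ on intervals of generation $k$. With $A$ in place of $A_n$, the integrals are continuous and decrease to $U$. Away from $J$ the $R_n$ converge uniformly. Thus $R_n\to R$ pointwise, where $R$ is upper semicontinuous and equals $U+\mathcal R$ near $J$. Moreover, each point with $r'>R(t)$ has a neighbourhood which misses the bunches of $u_n$ for large $n$.

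So $\nabla u=y(t)$ on $\{0\le r'\le R(t)\}$, and $\Delta u=3$ on the connected open set obtained from $X$ by removing $\{u=0\}$ and the four copies of this closed set. There $|\omega|\le1$, with strict inequality somewhere and hence everywhere. That open set is therefore $X\cap\Omega_2$. In the chart, each quarter of $\Gamma$ is the boundary of $\{r'\le R(t)\}$ within $\{r'>0\}$. On $J$, \eqref{bunch} and \eqref{system} show that $\beta$ is comparable to $e^{-W}$. Hence the rays with $t\in\mathcal C$ are stray. Their lengths are bounded below, so they cover positive area.

By Lemma \ref{pot},
\begin{equation}\label{final}
R+Ar\ \text{ oscillates by at most }Ck2^{-k}\text{ on }\mathcal C\cap I,\ \text{ for $I$ of generation }k .
\end{equation}
It remains to choose $r$.

\emph{Proof of (1).} Let $\mathcal C'\subset\mathcal C$ be closed, of positive measure, and nowhere dense in $\mathcal C$. Write $\mathcal C\setminus\mathcal C'$ as a disjoint union of sets $\mathcal C\cap I$. Let $r_I=1$ for these intervals and $r_I=0$ for all others, so that $r=1_{\mathcal C\setminus\mathcal C'}$. Each $t\in\mathcal C'$ is a limit of points $t_j\in\mathcal C\setminus\mathcal C'$, and $R(t_j)\to R(t)-A(t)$ by \eqref{final}. So $\Gamma$ contains
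\[
\{(t,r')\mid t\in\mathcal C',\ R(t)-A(t)\le r'\le R(t)\},
\]
which has positive area.

\emph{Proof of (2).} Let $b_1,b_2,\ldots\in\{0,1\}$ be the binary address of $t\in\mathcal C$. Take $r=\sum_{j\ge1}2^{-j}b_{n_j}$, where $n_j=\lceil j/(2-d)\rceil$ if $d<2$ and $n_j=j^2$ if $d=2$. The series converges uniformly. So $R$ is continuous, and each quarter of $\Gamma$ is its graph, which is smooth off $\mathcal C$.

Let $N_k$ be the cardinality of $\{1,\dots,k\}\cup\{n_1,\dots,n_k\}$; then $N_k/k\to d$. Fixing these digits divides $\mathcal C$ into $2^{N_k}$ sets of equal measure. By \eqref{final}, the graph over each set has diameter at most $Ck2^{-k}$. Since $A$ is positive, a square of side $2^{-k}$ meets the graph over at most $Ck$ of them. The first fact bounds the Hausdorff dimension above by $d$. The second bounds it below by $d$, through the mass distribution principle \cite{Fal}.
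\end{proof}

\begin{thebibliography}{99}
\bibitem{Caf} L.~A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. \textbf{4} (1998), 383--402.
\bibitem{Cal} A.~P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965), 1092--1099.
\bibitem{CFZ} S. Chen, A. Figalli and Y.~R.-Y. Zhang, \emph{Global regularity and free boundary geometry in the planar Chon\'e--Rochet model}, arXiv:2603.21196.
\bibitem{Fal} K. Falconer, \emph{Fractal Geometry}, 2nd ed., Wiley, 2003.
\bibitem{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on Analytic Differential Equations}, Amer. Math. Soc., 2008.
\bibitem{LS} H. Lewy and G. Stampacchia, \emph{On the regularity of the solution of a variational inequality}, Comm. Pure Appl. Math. \textbf{22} (1969), 153--188.
\bibitem{MOR} R.~J. McCann, L.~D. O'Brien and C. Rankin, \emph{On the Hausdorff dimension and singularities of the monopolist's free boundary curve}, arXiv:2603.14100.
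\bibitem{MRZ} R.~J. McCann, C. Rankin and K.~S. Zhang, \emph{The monopolist's free boundary problem in the plane}, arXiv:2412.15505.
\bibitem{MZ} R.~J. McCann and K.~S. Zhang, \emph{A duality and free boundary approach to adverse selection}, preprint, 2023.
\bibitem{MR} M. Mussa and S. Rosen, \emph{Monopoly and product quality}, J. Econom. Theory \textbf{18} (1978), 301--317.
\bibitem{RC} J.-C. Rochet and P. Chon\'e, \emph{Ironing, sweeping, and multidimensional screening}, Econometrica \textbf{66} (1998), 783--826.
\bibitem{Sch} D.~G. Schaeffer, \emph{Some examples of singularities in a free boundary}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977), 133--144.
\end{thebibliography}

\end{document}
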